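# Homotopy groups as obstructions to Galois embedding problems

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $F$ be a finitely generated field of characteristic $\neq 2$ and Kronecker dimension $d+1\geq 3$. To every map $f$ from the sphere $S^{d-1}$ to a finite complex we attach a finite embedding problem over $F$. It is solvable over every henselisation of $F$, and it is solvable over $F$ iff $f$ is null-homotopic. It follows that solvability of embedding problems over $F$ is undecidable, even for problems known to be solvable everywhere locally and over an extension of odd degree.

# Introduction

An **embedding problem** over a field $F$ with absolute Galois group $G_F$ is a pair of epimorphisms $\varphi:G_F\twoheadrightarrow B$, $\beta:A\twoheadrightarrow B$, where $A$ and $B$ are finite groups. It is **solvable over** an extension $E$ of $F$ if the composite $G_E\to G_F\to B$ lifts to a continuous homomorphism $G_E\to A$. It is **locally solvable** if it is solvable over every real closure of $F$ and over every henselisation of $F$ w.r.t. a non-trivial valuation, of whatever rank.

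The **Kronecker dimension** of a finitely generated field is its transcendence degree over the prime field, increased by $1$ in characteristic $0$. Thus $\mathbf F_p(x,y,z)$ and $\mathbf Q(x,y)$ have Kronecker dimension $3$.

We are concerned with two questions: whether solvability of embedding problems can be decided, and to what extent it is governed by the decomposition subgroups of $G_F$.

**Theorem 1** *Let $F$ be a finitely generated field of characteristic $\neq 2$ and Kronecker dimension $\geq 3$. There are an epimorphism $\varphi:G_F\twoheadrightarrow B$ onto a finite elementary abelian $2$-group and a computable sequence of epimorphisms $\beta_n:A_n\twoheadrightarrow B$, each $A_n$ a finite $2$-group of class $\leq 2$, such that*

*(a) each problem $(\varphi,\beta_n)$ is locally solvable;*

*(b) each problem $(\varphi,\beta_n)$ is solvable over an extension of $F$ of odd degree;*

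*(c) the set of those $n$ for which $(\varphi,\beta_n)$ is solvable over $F$ is not recursive.*

The bound on the class cannot be lowered: if $\ker\beta$ is an abelian $2$-group, then (b) implies solvability over $F$, by restriction and corestriction. In geometric terms we obtain

**Theorem 1'** *For $F$ as above, no algorithm decides whether a homogeneous space of $SL_N$ with finite stabilisers has an $F$-rational point ($N$ being part of the input). This remains so for spaces which have a zero-cycle of degree $1$ and points over all henselisations and real closures of $F$.*

Koenigsmann showed that solvability of an embedding problem is an existential property of the field ([Ko], Observation 5.3; see also [BPS]). He pointed out that this could bear on the decidability of the inverse Galois problem over $\mathbf Q$, should the existential theory of $\mathbf Q$ be decidable. That theory has recently been announced to be undecidable [OA]. Undecidability of an existential theory does not, however, settle the question for embedding problems, since these correspond to very special, geometrically unirational varieties. Over number fields, indeed, embedding problems with supersolvable kernel are controlled by the Brauer–Manin obstruction (Harpaz–Wittenberg [HW]), and so are those with solvable kernel (Demeio [De]). Obstructions of a similar kind have been studied over two-dimensional geometric fields ([IL], [GL]). By Theorem 1, no computable obstruction can be complete for the fields considered here.

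As to the second question, suppose that $G_F$ is projective relative to some decomposition subgroups. Then an embedding problem which is solvable on these subgroups is solvable ([Ko], Proposition 1.4). This applies to regularly closed fields ([Ko], Theorem 2, after Pop and Ershov). Finitely generated maximal pro-$\ell$ Galois groups of fields containing the $\ell$-th roots of unity are likewise assembled freely from local pieces, by Pstrągowski's proof of the elementary type conjecture [Ps]. Our main result shows that for finitely generated fields the gap between local and global solvability contains the homotopy groups of all finite complexes.

Below, $S^{d-1}$ is triangulated as an iterated barycentric subdivision of the boundary of a $d$-simplex. A map $f$ defined on $S^{d-1}$ has **odd order** if its composite with some self-map of $S^{d-1}$ of odd degree is null-homotopic.

**Theorem 2** *Let $F$ be a finitely generated field of characteristic $\neq 2$ and Kronecker dimension $d+1\geq 3$. There are an epimorphism $\varphi:G_F\twoheadrightarrow B$ onto an elementary abelian $2$-group of rank $\leq 2d+5$ and an algorithm which attaches to each simplicial map $f:S^{d-1}\to\Delta$ into a finite complex an epimorphism $\beta_f:A_f\twoheadrightarrow B$, with $A_f$ a finite $2$-group of class $\leq 2$, such that*

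*(a) $(\varphi,\beta_f)$ is locally solvable;*

*(b) $(\varphi,\beta_f)$ is solvable over an extension of odd degree if $f$ has odd order;*

*(c) $(\varphi,\beta_f)$ is solvable over $F$ iff $f$ is null-homotopic.*

Whereas [Ko] deals with finitely many valuations, we use a $d$-dimensional simplex of them, inside the Berkovich skeleton of a torus. A solution of our embedding problem is a tuple of square classes. The slopes mod $2$ of these classes cut out a closed cover of the simplex, and a parity argument forces prescribed pairs of its members to be disjoint. The nerve of the cover then yields a null-homotopy. Conversely, a null-homotopy is approximated by the values of rational functions. The resulting inequalities make certain symbols of top degree vanish locally, hence globally. The method gives nothing in characteristic $2$ or in Kronecker dimension $\leq 2$.

The closest precursors are one-dimensional: loops in the reduction graph of a curve obstruct the local-global principle for torsors under finite groups ([CPS], §6, and [HHK]). Our systems of symbols are essentially the positive primitive formulas of quadratic form theory, for which a failure of a local-global principle over the orderings of $\mathbf R(x,y)$ was found in [GM]. The idea of expressing conditions on valuations by Pfister forms, via Kato's Hasse principle, comes from work of Pop and of Dittmann–Pop (see [DP]). The use of the identity $1-uv=(1-u)+u(1-v)$ is familiar from the theory of rigid elements.

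# 1 Embedding problems from systems of symbols

All fields have characteristic $\neq 2$. We write $H^q(E)=H^q(G_E,\mathbf F_2)$, and $(f_1,\ldots,f_q)\in H^q(E)$ for the cup product of the Kummer classes of $f_1,\ldots,f_q\in E^\times$. By the Milnor conjectures and the Arason–Pfister theorem ([V], [OVV], [La]), this **symbol** vanishes iff the Pfister form $\bigotimes_i\langle 1,-f_i\rangle$ is isotropic over $E$.

**Definition 1.1** *Let $c_1=-1,c_2,\ldots,c_r\in F^\times$. A **system** with parameters $c_1,\ldots,c_r$ is a finite set of equations $(M_1,\ldots,M_q)=0$, where $q\geq 2$ and the $M_i$ are monomials in the parameters and in some unknowns. It is **solvable over** $E\supseteq F$ if the equations hold over $E$ for some values of the unknowns in $E^\times$.*

**Proposition 1.2** *Let $\varphi:G_F\twoheadrightarrow B\leq\mathbf F_2^r$ be given by the Kummer characters of $c_1,\ldots,c_r$. From a system with these parameters one can compute a finite $2$-group $A$ of class $\leq 2$ and an epimorphism $\beta:A\twoheadrightarrow B$ such that, for every $E\supseteq F$, the system is solvable over $E$ iff $(\varphi,\beta)$ is.*

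*Proof:* We first reduce to $q=2$. The entries $h_1,\ldots,h_m$ of the Pfister form of an equation are monomials. The form is isotropic iff $\langle h_1,\ldots,h_{m-1}\rangle$ represents $-h_m$. By induction, this holds iff there are non-zero elements
$$z_1=h_1,\ z_2,\ \ldots,\ z_{m-1}=-h_m$$
such that $\langle z_{j-1},h_j\rangle$ represents $z_j$ for $2\leq j\leq m-1$. The last condition says that $(z_{j-1}z_j,\,h_jz_j)=0$.

So let the equations be $(M_e,M_e')=0$ for $e=1,\ldots,N$, in $s$ unknowns. Through its exponents, each monomial defines a linear form on $V=\mathbf F_2^{r+s}$. Let $\tilde A$ be the set $\mathbf F_2^N\times V$ with multiplication
$$(z,v)(z',v')=\bigl(z+z'+(M_e(v)M'_e(v'))_e,\ v+v'\bigr).$$
This is a central extension of $V$. A homomorphism $G_E\to V$ is a tuple of $r+s$ square classes, and the obstruction to lifting it to $\tilde A$ is the tuple of the symbols $(M_e,M'_e)$. Take for $A$ the preimage of $B$ under $\tilde A\to V\to\mathbf F_2^r$. $\square$

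# 2 Tools from valuation theory

For a valuation $w$ on a field $E$, we denote the value group by $\Gamma_w$ and a henselisation by $E_w$. Our general reference is [EP].

Throughout Sections 2 and 3, $k$ is a global field with two distinct finite places $\mathfrak p,\mathfrak p'$ of odd residue characteristic. We fix an element $t\in k$ which is a uniformiser at both places, and an element $\epsilon\in k$ which is a unit with non-square residue at both. By the Hasse reciprocity law there is a class
$$\alpha=(\alpha_1,\alpha_2)\in H^2(k)$$
which is locally non-zero exactly at $\mathfrak p$ and $\mathfrak p'$. Over the completions at these two places, and hence over the henselisations, $\alpha=(\epsilon,t)$.

Let $d\geq 2$ and $K=k(x_1,\ldots,x_d)$. For non-zero elements $f,g$ of an extension of $K$, we write $f\perp g$ as an abbreviation for the equations
$$(\alpha_1,\alpha_2,f,g,x_{i_1},\ldots,x_{i_{d-2}})=0\qquad(1\leq i_1<\cdots<i_{d-2}\leq d).$$

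## 2.1 Admissible valuations

Call a valuation on an extension of $k$ **admissible** if it lies over $\mathfrak p$ or $\mathfrak p'$ and $\epsilon$ is not a square in its residue field. Restrictions of admissible valuations to subfields containing $k$ are admissible.

**Observation 2.1** *Let $w$ be a valuation on $E\supseteq k$ lying over $\mathfrak p$ or $\mathfrak p'$.*

*(a) If $w$ is admissible, then $w(a^2-\epsilon b^2)=2\min(w(a),w(b))$ for all $a,b\in E$.*

*(b) If $w$ is admissible and $w(f_1),\ldots,w(f_q)$ are linearly independent in $\Gamma_w/2\Gamma_w$, then $(\epsilon,f_1,\ldots,f_q)\neq 0$.*

*(c) If $\alpha\neq 0$ over $E_w$, then $w$ is admissible.*

*Proof:* (a) is clear. The Pfister form in (b) is an orthogonal sum of multiples of $\langle 1,-\epsilon\rangle$. By (a), the summands are anisotropic and take their values in distinct cosets of $2\Gamma_w$, so the sum is anisotropic. In (c), if $w$ were not admissible, then $\epsilon$ would be a square in $E_w$, and $\alpha=(\epsilon,t)$ would vanish. $\square$

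Consider the compact set
$$H=\{(\tau,\xi)\in\mathbf R\times\mathbf R^d\mid \tau\geq 0,\ \max(\tau,|\xi_1|,\ldots,|\xi_d|)=1\}.$$
For an admissible valuation $w$ on $K$, put $\|w\|=\max(w(t),|w(x_1)|,\ldots,|w(x_d)|)>0$. The convex subgroup of $\Gamma_w$ generated by $\|w\|$ has a unique order-preserving homomorphism $\gamma\mapsto\gamma^\circ$ to $\mathbf R$ with $\|w\|^\circ=1$. When writing $w(f)^\circ$ we imply that $w(f)$ lies in this subgroup. The **position** of $w$ is
$$P_w=(w(t)^\circ,w(x_1)^\circ,\ldots,w(x_d)^\circ)\in H.$$
The position of an admissible valuation on an extension of $K$ is that of its restriction to $K$.

Let $\mathcal P$ be the smallest $\mathbf Q$-vector space of functions on $\mathbf R^{d+1}$ which contains the coordinates and is closed under $\min$. Its elements are piecewise linear and positively homogeneous.

**Lemma 2.2** *Let $\psi\in\mathcal P$. For every sufficiently divisible integer $N>0$ there is some $s\in K^\times$ with $w(s)^\circ=N\psi(P_w)$ for all admissible $w$ on $K$.*

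*Proof:* This holds for the coordinates. Products and powers show that the functions for which it holds form a $\mathbf Q$-vector space. If $s$ and $s'$ serve for $N\psi$ and $N\psi'$, then $s^2-\epsilon s'^2$ serves for $2N\min(\psi,\psi')$, by Observation 2.1(a). $\square$

**Corollary 2.3** *Given finitely many continuous functions $\phi_\kappa:H\to\mathbf R$ and monomials $m_\kappa$ in $t,x_1,\ldots,x_d$, there are an integer $N>0$ and elements $u_\kappa\in m_\kappa K^{\times 2}$ such that*
$$|N^{-1}w(u_\kappa)^\circ-\phi_\kappa(P_w)|<1$$
*for all $\kappa$ and all admissible $w$ on $K$. In particular, $w(u_\kappa)>0$ if $\phi_\kappa(P_w)\geq 1$, and $w(u_\kappa)<0$ if $\phi_\kappa(P_w)\leq -1$.*

*Proof:* On $H$, the vector lattice $\mathcal P$ separates points and contains the constant $1$. By the Stone–Weierstrass theorem there are $\psi_\kappa\in\mathcal P$ with $|\psi_\kappa-\phi_\kappa|<\frac12$ on $H$. For $N$ large and sufficiently divisible, choose $s_\kappa$ with $w(s_\kappa)^\circ=\frac N2\psi_\kappa(P_w)$. Since $|w(m_\kappa)^\circ|\leq\deg m_\kappa$, we may take $u_\kappa=m_\kappa s_\kappa^2$. $\square$

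## 2.2 Monomial valuations

For $\xi\in\mathbf R^d$, let $v_\xi$ be the valuation on $K$ given on polynomials by
$$v_\xi\Bigl(\sum_\mu c_\mu x^\mu\Bigr)=\min_\mu\,(\mathrm{ord}_{\mathfrak p}\,c_\mu+\mu\cdot\xi).$$
Let $\mathcal O$ be the valuation ring of the completion $k_{\mathfrak p}$, put $z_i=tx_i$, and let
$$\hat K=\mathrm{Frac}\,\mathcal O[[z_1,\ldots,z_d]]\supseteq K.$$
For $\xi\in(-1,1)^d$ the same formula extends $v_\xi$ to $\hat K$. For an element of $\mathcal O[[z_1,\ldots,z_d]]$ we have $\mathrm{ord}_{\mathfrak p}\,c_\mu\geq|\mu|$, so on a compact subset of $(-1,1)^d$ only finitely many terms contribute to the minimum. Hence, for $f\in\hat K^\times$, the function $\xi\mapsto v_\xi(f)$ on such a set is continuous and piecewise affine, with finitely many pieces and integer coefficients.

Call $\xi$ **generic** if $1,\xi_1,\ldots,\xi_d$ are linearly independent over $\mathbf Q$. The minimum is then attained by a single term. So $v_\xi$ has value group $\mathbf Z\oplus\bigoplus_i\mathbf Z\xi_i$ and the same residue field as $\mathfrak p$; in particular it is admissible. It is the only real valuation on $K$ which prolongs $\mathrm{ord}_{\mathfrak p}$ and has the values $\xi_i$ on the $x_i$.

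A **cell** is a closed $d$-dimensional rational polytope $C\subseteq(-1,1)^d$. If $v_\xi(f)=r_0+\sum r_i\xi_i$ for all $\xi\in C$, we define the **slope** of $f$ on $C$ by
$$\lambda_C(f)=(r_0,\ldots,r_d)\bmod 2\ \in\mathbf F_2^{d+1}.$$
Slopes are additive in $f$. The slope of a monomial in $t,x_1,\ldots,x_d$ does not depend on $C$, and we omit the index.

**Lemma 2.4** *Let $C,D$ be cells, and consider only elements of $\hat K^\times$ whose slopes on $C$ and $D$ are defined.*

*(a) If $(f,g)=0$, then $\lambda_C(f),\lambda_C(g)$ are linearly dependent.*

*(b) If $f\perp g$, then $\lambda(t),\lambda_C(f),\lambda_C(g)$ are linearly dependent.*

*(c) If $C\cap D\neq\emptyset$, then the vectors $\lambda_C(f)-\lambda_D(f)$ do not span $\mathbf F_2^{d+1}$.*

*Proof:* For generic $\xi\in C$, the slope $\lambda_C(f)$ is the class of $v_\xi(f)$ in $\Gamma_{v_\xi}/2\Gamma_{v_\xi}$. So (a) follows from Observation 2.1(b). If the vectors in (b) were independent, we could complete them to a basis by $d-2$ of the $\lambda(x_i)$. Since $\alpha=(\epsilon,t)$ over $\hat K$, the same observation would contradict $f\perp g$.

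For (c), choose a rational point of $C\cap D$ and write it as $\xi=(\nu_1,\ldots,\nu_d)/\nu_0$ with $\nu=(\nu_0,\ldots,\nu_d)$ a primitive integer vector. Then
$$\nu\cdot\lambda_C(f)\equiv\nu_0v_\xi(f)\equiv\nu\cdot\lambda_D(f)\pmod 2$$
for all $f$, and $\nu\not\equiv 0\pmod 2$. $\square$

The next lemma provides the extensions of odd degree.

**Lemma 2.5** *Let $m$ be an odd integer. There are a $k$-embedding $\Phi:K\to K$ and a continuous, positively homogeneous map $T:\mathbf R^d\to\mathbf R^d$ of topological degree $m$, with $T^{-1}(0)=\{0\}$, such that*

*(a) $\Phi(x_i)\in x_iK^{\times 2}$ for all $i$;*

*(b) if $w$ is admissible with $P_w=(\tau,\xi)$, then $P_{w\circ\Phi}$ is a positive multiple of $(\tau,T\xi)$;*

*(c) $[K:\Phi(K)]$ is odd.*

*Proof:* Take a map of degree $m$ from the boundary of $[-1,1]^d$ to $\mathbf R^d\setminus\{0\}$. By Stone–Weierstrass, approximate it closely by $\Psi=(\psi_1,\ldots,\psi_d)$, where the $\psi_i\in\mathcal P$ do not involve $\tau$. For $N$ large and sufficiently divisible, put
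$$T=\mathrm{id}+2N\Psi.$$
This map has degree $m$ and vanishes only at $0$. On each of finitely many rational cones it is given by an integer matrix congruent to the identity mod $2$. By Lemma 2.2 there are $y_i\in x_iK^{\times2}$ with $(w(y_i)^\circ)_i=T\xi$ whenever $P_w=(\tau,\xi)$. By homogeneity, $(v_\xi(y_i))_i=T\xi$ for all generic $\xi\in\mathbf R^d$.

Fix a generic $\eta\in\mathbf R^d$. The points of $T^{-1}(\eta)$ are generic, so they lie in the interiors of the cones. Their number is therefore congruent to $m$ mod $2$, hence odd. If $\xi$ is one of them, the values $v_\xi(t),v_\xi(y_1),\ldots,v_\xi(y_d)$ are independent over $\mathbf Q$. So the $y_i$ are algebraically independent over $k$, and $\Phi(x_i)=y_i$ defines an embedding satisfying (a) and (b).

Let $v$ be the real valuation on $\Phi(K)$ prolonging $\mathrm{ord}_{\mathfrak p}$ with $v(y_i)=\eta_i$. The degree $[K:\Phi(K)]$ is the sum of the local degrees of the prolongations $w$ of $v$ to $K$. Each local degree is the product of ramification index, residue degree and defect, and the defect is odd by Ostrowski's lemma.

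If the ramification index of $w$ is odd, then $w(t)$ and the $w(y_i)$ are independent in $\Gamma_w/2\Gamma_w$. By (a), so are $w(t)$ and the $w(x_i)$. These values are then independent over $\mathbf Q$, whence $w=v_\xi$ for some $\xi\in T^{-1}(\eta)$. Conversely, each such $v_\xi$ prolongs $v$, with residue degree $1$ and with odd ramification index $|\det T'(\xi)|$. So an odd number of local degrees are odd, which proves (c). $\square$

## 2.3 A local-global principle for symbols

We use the following results, the first two of which were conjectured by Kato [Ka].

**Facts 2.6** *(a) (Jannsen [Ja], Theorem 0.1) Let $E$ be a finitely generated regular extension, of transcendence degree $d$, of a global field $k'$ of characteristic $\neq 2$. Then $H^{d+2}(E)\to\prod_{\mathfrak q}H^{d+2}(Ek'_{\mathfrak q})$ is injective, where $\mathfrak q$ ranges over all places of $k'$ and $Ek'_{\mathfrak q}=\mathrm{Frac}(E\otimes_{k'}k'_{\mathfrak q})$.*

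*(b) (Kerz–Saito [KS], Theorem 8.1) Let $R$ be the valuation ring of a non-archimedean local field of odd residue characteristic. Let $X$ be an integral regular scheme, projective and flat of relative dimension $e$ over $R$, with function field $M$. Then every non-zero class in $H^{e+2}(M)$ has a non-zero residue at some point of codimension $1$ of $X$.*

*(c) (Gabber, [ILO], Exposé X, Theorem 2.4) For $R$ as in (b), every finitely generated extension of $\mathrm{Frac}\,R$ has a finite extension of odd degree which is the function field of such an $X$.*

**Proposition 2.7** *Let $E/K$ be separable algebraic and let $f,g\in K^\times$. Assume that for every admissible valuation $w$ on $E$, one of $f,g$ is a square in $E_w$. Then $f\perp g$ holds over $E$.*

*Proof:* We begin with the following

**Claim:** *Let $M$ be finitely generated of transcendence degree $e$ over a local field as in Fact 2.6(b), and let $0\neq\gamma\in H^{e+2}(M)$. Then $\gamma\neq 0$ over $M_w$ for some prolongation $w$ of the valuation of the local field.*

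For $e=0$ the field $M$ is itself henselian. Let $e>0$. Since $\gamma$ survives extensions of odd degree, Facts 2.6(b),(c) allow us to assume that $M$ has a model $X$ with a point $z$ of codimension $1$ at which $\gamma$ has a non-zero residue $\bar\gamma$. If $z$ lies in the special fibre, take for $w$ the discrete valuation $v_z$. Otherwise, induction gives a valuation $\bar w$ on the residue field $\kappa(z)$ with $\bar\gamma\neq0$ over $\kappa(z)_{\bar w}$. Let $w$ be the composite of $v_z$ and $\bar w$. Then $v_z$ extends to $M_w$ with the same value group and with residue field $\kappa(z)_{\bar w}$. So $\gamma\neq 0$ over $M_w$, and the claim is proved.

Now let $\gamma\in H^{d+2}(K)$ be one of the symbols defining $f\perp g$, and suppose that $\gamma\neq 0$ over $E$. We shall find a valuation $w$ on $E$, lying over $\mathfrak p$ or $\mathfrak p'$, with $\gamma\neq 0$ over $E_w$. Since $\gamma$ is a multiple of $\alpha$, such a $w$ is admissible by Observation 2.1(c), contradicting the hypothesis.

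If $E/K$ is finite, then $E$ is regular over the algebraic closure $k'$ of $k$ in $E$. By Fact 2.6(a), $\gamma\neq0$ over some $Ek'_{\mathfrak q}$. Then $\alpha\neq 0$ over $k'_{\mathfrak q}$, so $\mathfrak q$ lies over $\mathfrak p$ or $\mathfrak p'$. Apply the claim to $Ek'_{\mathfrak q}$ and restrict the valuation to $E$.

In general, let $\mathcal W$ be the set of valuation rings of $K^{sep}$ lying over $\mathfrak p$ or $\mathfrak p'$. It is a closed subset of $\{0,1\}^{K^{sep}}$ on which $G_K$ acts continuously, and the stabilisers are the decomposition groups $D_w$. For a finite subextension $E'/K$ of $E/K$, let $\mathcal W(E')$ consist of those $w$ for which $\gamma\neq0$ on $D_w\cap G_{E'}$. We have just seen that $\mathcal W(E')\neq\emptyset$.

The set $\mathcal W(E')$ is closed. Indeed, if $\gamma$ vanishes on $D_w\cap G_{E'}$, it vanishes on an open subgroup containing this group, and that open subgroup contains $D_{w'}\cap G_{E'}$ for all $w'$ near $w$. By compactness, some $w$ lies in every $\mathcal W(E')$, and then $\gamma\neq 0$ on $D_w\cap G_E$. $\square$

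# 3 The system of a simplicial complex

Define linear forms on $\mathbf R^d$ by $\ell_j(\xi)=(d+1)\xi_j$ for $1\leq j\leq d$, and $\ell_0=-\ell_1-\cdots-\ell_d$. Then
$$Q=\{\xi\mid \ell_j(\xi)\leq 1\text{ for }j=0,\ldots,d\}$$
is a $d$-simplex in $(-1,1)^d$, with barycentre $0$ and facets $Q_j=Q\cap\{\ell_j=1\}$.

Let $\Delta$ be a simplicial complex on the vertex set $\{1,\ldots,n\}$, containing a subdivision of $\partial Q$ as a subcomplex. After one barycentric subdivision we may assume that any set of pairwise adjacent vertices spans a simplex of $\Delta$, and that a simplex with all its vertices in $Q_j$ lies in $Q_j$. We regard $\Delta$ as a subset of
$$\Sigma=\{\rho\in\mathbf R^n\mid\rho_i\geq 0,\ \textstyle\sum\rho_i=1\}.$$
In this section we prove

**Proposition 3.1** *There are $g_0,\ldots,g_d\in K^\times$ with the following property. From each $\Delta$ as above one can compute a system $\mathcal S(\Delta)$ with parameters $-1,t,\alpha_1,\alpha_2,x_1,\ldots,x_d,g_0,\ldots,g_d$ such that, for the inclusion $\iota:\partial Q\to\Delta$,*

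*(a) if $\mathcal S(\Delta)$ is solvable over $\hat K$, then $\iota$ is null-homotopic;*

*(b) if $\iota$ is null-homotopic, then $\mathcal S(\Delta)$ is solvable over $K$;*

*(c) if $\iota$ has odd order, then $\mathcal S(\Delta)$ is solvable over an extension of $K$ of odd degree;*

*(d) $\mathcal S(\Delta)$ is solvable over every real closure of $K$ and over every henselisation of $K$ w.r.t. a non-trivial valuation.*

## 3.1 The equations

Apply Corollary 2.3 to the function $5-8\ell_j(\xi)$ and the monomial $x_2$, and let $g_j=1-u$ for the resulting $u\in x_2K^{\times 2}$. For admissible $w$ on $K$ with $P_w=(\tau,\xi)$ we then have

**(G1)** if $\ell_j(\xi)\leq\frac12$, then $g_j$ is a square in $K_w$;

**(G2)** if $\ell_j(\xi)\geq\frac34$, then $w(g_j)\equiv w(x_2)\bmod 2\Gamma_w$.

Put $m_l=x_l$ for $1\leq l\leq d$, and $m_{d+1}=tx_1x_d$. The slopes $\lambda(m_l)$ form a basis of $\mathbf F_2^{d+1}$. Moreover, any two neighbours in the cyclic sequence $\lambda(m_1),\ldots,\lambda(m_{d+1})$ are linearly independent modulo $\lambda(t)$.

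The unknowns of $\mathcal S(\Delta)$ are $a_{il}$ ($1\leq i\leq n$, $1\leq l\leq d+1$) and $e_0,\ldots,e_n$. The equations are

**(S1)** $(a_{il},\,m_l)=0$ and $(e_i,\,x_1^ix_2)=0$, for all $i$ and $l$;

**(S2)** $(e_{i-1}e_i,\ x_1^{i-1}x_2\,a_{i1}e_i)=0$, for $1\leq i\leq n$;

**(S3)** $e_0\perp x_1$ and $-x_1^nx_2e_n\perp x_1$;

**(S4)** $a_{il}\perp -m_{l+1}a_{i,l+1}$, for all $i$ and $1\leq l\leq d$;

**(S5)** $a_{i,d+1}\perp a_{i'1}$, for distinct non-adjacent vertices $i,i'$;

**(S6)** $g_j\perp a_{i1}$, whenever the vertex $i$ does not lie in $Q_j$.

## 3.2 From solutions to maps

*Proof of Proposition 3.1(a):* Fix a solution over $\hat K$. Decompose $Q$ into finitely many cells on which the slopes of all unknowns and all $g_j$ are defined. Say that one of these elements is **on** in the cell $C$ if its slope on $C$ is non-zero, and **off** otherwise. By (S1) and Lemma 2.4(a),
$$\lambda_C(a_{il})\in\{0,\lambda(m_l)\},\qquad\lambda_C(e_i)\in\{0,\lambda(x_1^ix_2)\}.$$
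Let $X_i$ be the union of the cells in which $a_{i1}$ is on. It is a closed subset of $Q$.

**1.** *The sets $X_i$ cover $Q$.* By (S3) and Lemma 2.4(b), in every cell $e_0$ is off and $e_n$ is on. Suppose that $e_{i-1}$ and $a_{i1}$ are both off in $C$. By (S2), the vectors $\lambda_C(e_i)$ and $\lambda(x_1^{i-1}x_2)+\lambda_C(e_i)$ are then dependent. Hence
$$\lambda_C(e_i)\in\{0,\lambda(x_1^{i-1}x_2)\}\cap\{0,\lambda(x_1^ix_2)\}=\{0\}.$$
If all $a_{i1}$ were off in $C$, induction would therefore show that $e_n$ is off in $C$, a contradiction.

**2.** *If $i\neq i'$ are non-adjacent, then $X_i\cap X_{i'}=\emptyset$.* By (S4) and Lemma 2.4(b), if $a_{il}$ is on in a cell, then so is $a_{i,l+1}$. Now let $a_{i1}$ be on in $C$ and $a_{i'1}$ be on in $D$. Then all $a_{il}$ are on in $C$. By (S5), $a_{i,d+1}$ is off in $D$, so all $a_{il}$ are off in $D$. Thus
$$\lambda_C(a_{il})-\lambda_D(a_{il})=\lambda(m_l)\qquad(l=1,\ldots,d+1).$$
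These vectors span $\mathbf F_2^{d+1}$, so $C\cap D=\emptyset$ by Lemma 2.4(c).

**3.** *If the vertex $i$ does not lie in $Q_j$, then $X_i\cap Q_j=\emptyset$.* A cell $C$ meeting $Q_j$ contains a generic point $\xi$ with $\ell_j(\xi)\geq\frac34$. The position of $v_\xi$ is $(1,\xi)$, so $\lambda_C(g_j)=\lambda(x_2)$ by (G2). By (S6), $a_{i1}$ is off in $C$.

**4.** Sufficiently small open neighbourhoods of the $X_i$ in $Q$ retain the properties in 1–3. A partition of unity subordinate to them is a continuous map $\rho:Q\to\Sigma$. At every point, the vertices $i$ with $\rho_i>0$ are pairwise adjacent, so $\rho(Q)\subseteq\Delta$. Likewise $\rho(Q_j)\subseteq Q_j$ for each $j$. Hence the straight-line homotopy from $\rho|_{\partial Q}$ to the identity stays in $\partial Q$. So $\iota$ is homotopic to $\rho|_{\partial Q}$, which extends over $Q$. $\square$

## 3.3 From maps to solutions

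The remaining parts of the proposition all follow from one lemma. In it, the parameters $g_j$ may be arbitrary elements of $K^\times$.

**Lemma 3.2** *Let $E/K$ be separable algebraic and let $\rho:H\to\Sigma$ be continuous. Assume that for every admissible valuation $w$ on $E$,*

*(i) $\rho(P_w)\in\Delta$;*

*(ii) for each $j$, either $\rho(P_w)\in Q_j$ or $g_j$ is a square in $E_w$.*

*Then (S1)–(S6) are solvable over $E$.*

*Proof:* Put $R=(2d+2)n+2$ and consider the functions
$$\phi_0=1,\qquad\phi_{il}=2(d+1-l)+1-R\rho_i$$
on $H$. Corollary 2.3 provides corresponding elements $u_0\in x_2K^{\times2}$ and $u_{il}\in m_lK^{\times2}$. Put
$$b_i=u_0u_{11}u_{21}\cdots u_{i1}\in x_1^ix_2K^{\times 2},\qquad a_{il}=1-u_{il},\qquad e_i=1-b_i.$$
The $a_{il}$ and $e_i$ are non-zero, since the $u_{il}$ and $b_i$ are not squares in $K$. The equations (S1) are Steinberg relations. So are the equations (S2), because
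$$\frac{e_{i-1}}{e_i}+\frac{b_{i-1}a_{i1}}{e_i}=1.$$

For the other equations we use Proposition 2.7. Let $w$ be admissible on $E$, and evaluate all functions at $P_w$. If $w(u)>0$, then $1-u$ is a square in $E_w$. If $w(u)<0$, then $-u(1-u)=u^2(1-u^{-1})$ is a square in $E_w$.

(S3): Since $\phi_0=1$, the element $e_0$ is a square. Further,
$$\phi_0+\sum_i\phi_{i1}=1+(2d+1)n-R=-(n+1),$$
and each of these $n+1$ functions is approximated with error $<1$. So $w(b_n)<0$, and $-x_1^nx_2e_n$ is a square.

(S4): Either $\phi_{il}\geq1$, and $a_{il}$ is a square, or $\phi_{i,l+1}=\phi_{il}-2\leq-1$, and $-m_{l+1}a_{i,l+1}$ is a square.

(S5): By (i), $\rho_i=0$ or $\rho_{i'}=0$. So $\phi_{i,d+1}\geq1$ or $\phi_{i'1}\geq 1$, and one of $a_{i,d+1}$, $a_{i'1}$ is a square.

(S6): By (ii), either $g_j$ is a square, or $\rho_i=0$ and $a_{i1}$ is a square. $\square$

We return to the $g_j$ fixed in Section 3.1. For $\xi\neq0$, let $\pi(\xi)$ be the point of $Q$ whose barycentric coordinate opposite to $Q_j$ is proportional to $\max(-\ell_j(\xi),0)$. Since $\sum\ell_j=0$, at least one of these numbers is zero and at least one is positive. So $\pi:\mathbf R^d\setminus\{0\}\to\partial Q$ is continuous and constant on rays, and
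$$\ell_j(\xi)\geq0\ \Longrightarrow\ \pi(\xi)\in Q_j.\tag{$*$}$$
In particular, $\pi|_{\partial Q}$ preserves each facet and is homotopic to the identity.

*Proof of Proposition 3.1(b):* Put $\rho(\tau,\xi)=\pi(\xi)$ outside the interior of $\{1\}\times\frac12Q\subseteq H$. As $\iota$ is null-homotopic, this extends to a map $\rho:H\to\Delta$. If $g_j$ is not a square in $K_w$ and $P_w=(\tau,\xi)$, then $\ell_j(\xi)>\frac12$ by (G1). So $\xi\notin\frac12Q$, and $\rho(P_w)\in Q_j$ by $(*)$. Now apply Lemma 3.2 with $E=K$. $\square$

*Proof of Proposition 3.1(c):* Let $m$ be odd and such that $\iota$ becomes null-homotopic when composed with a self-map of degree $m$. Take $\Phi$ and $T$ from Lemma 2.5. We show that $\mathcal S(\Delta)$ is solvable over the extension $\Phi:K\to K$. Since $\Phi$ fixes $k$ and the square classes of the $x_i$, this amounts to solving (S1)–(S6) over $K$ with $\Phi(g_j)$ in place of $g_j$.

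Choose $0<\delta<1$ with $T(\delta Q)\subseteq\frac12Q$, and put $\rho(\tau,\xi)=\pi(T\xi)$ outside the interior of $\{1\}\times\delta Q$. On the boundary of this simplex, $\rho$ is a map of degree $m$ to $\partial Q$. So it extends to $\rho:H\to\Delta$.

Let $w$ be admissible with $P_w=(\tau,\xi)$, and suppose that $\Phi(g_j)$ is not a square in $K_w$. Applying (G1) to the admissible valuation $w\circ\Phi$ and using Lemma 2.5(b), we get $\ell_j(T\xi)>\tau/2$. Hence $P_w\notin\{1\}\times\delta Q$, and $\rho(P_w)\in Q_j$ by $(*)$. Again Lemma 3.2 applies. $\square$

*Proof of Proposition 3.1(d):* Over a real closure $\alpha=0$, and we may set all unknowns equal to $1$.

Let $E=K_v$ with $v$ non-trivial. As $K$ is finitely generated, $v$ has finite rank. Passing to a coarsening only shrinks $E$, so we may assume that $v$ has rank $1$. Let $w$ be an admissible valuation on $E$. The field $E_w$ is not separably closed, and it is henselian w.r.t. both $v$ and $w$. By F. K. Schmidt's theorem ([EP], Theorem 4.4.1) these valuations are dependent. Hence $v$ is a coarsening of $w$.

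**Claim:** *The positions of the admissible valuations on $E$ lie in a finite union $W$ of linear hyperplanes of $\mathbf R^{d+1}$.*

We may assume that there is such a valuation. If the vector $(v(t),v(x_1),\ldots,v(x_d))$ is non-zero, every $P_w$ is a multiple of it, and we are done. Otherwise $v$ is trivial on $k$, since $v|_k$ is a coarsening of $\mathfrak p$ or $\mathfrak p'$ with $v(t)=0$. As $v$ is non-trivial on $K$, there is a non-zero polynomial $h=\sum c_\mu x^\mu\in k[x_1,\ldots,x_d]$ with $v(h)>0$. All its terms are $v$-units, so $w(h)$ exceeds the $w$-value of each term. Therefore two distinct terms have the same $w$-value, which gives
$$(\mu-\mu')\cdot\xi+\mathrm{ord}_{\mathfrak q}(c_\mu/c_{\mu'})\,\tau=0,$$
where $P_w=(\tau,\xi)$, $\mu\neq\mu'$ and $\mathfrak q\in\{\mathfrak p,\mathfrak p'\}$. There are finitely many such equations, and the claim is proved.

Choose $\xi_0\in\frac12Q$ with $(1,\xi_0)\notin W$. The map
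$$(\tau,\xi)\mapsto\pi(\xi-\tau\xi_0)\in\partial Q$$
is continuous on $H\setminus\{(1,\xi_0)\}$. Since $\Sigma$ is a simplex, its restriction to the closed set $H\cap W$ extends to a map $\rho:H\to\Sigma$ by Tietze's theorem. Condition (i) of Lemma 3.2 holds by the claim. If $g_j$ is not a square in $E_w$, then $\ell_j(\xi)>\frac12\geq\ell_j(\tau\xi_0)$ by (G1). So $(*)$ gives condition (ii). $\square$

# 4 Proof of Theorem 2

**1.** The field $F$ is a regular extension, of transcendence degree $d$, of a global field $k$. In characteristic $0$, take for $k$ the algebraic closure of $\mathbf Q$ in $F$. In characteristic $p$, take the algebraic closure of $\mathbf F_p(z)$ in $F$, where $z$ belongs to a separating transcendence basis of $F/\mathbf F_p$.

Choose a smooth geometrically integral $k$-variety with function field $F$, and spread it out. By the Lang–Weil estimate, for almost all places $\mathfrak p$ the resulting model is smooth over the local ring of $\mathfrak p$ and has a rational point on its special fibre. Fix such a $\mathfrak p$ of odd residue characteristic, and choose $\mathfrak p',t,\epsilon,\alpha$ as in Section 2.

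Let $t,z_1,\ldots,z_d\in F$ generate the maximal ideal at the chosen point. The completed local ring is $\mathcal O[[z_1,\ldots,z_d]]$. With $x_i=z_i/t$ we obtain
$$K=k(x_1,\ldots,x_d)\subseteq F\subseteq\hat K,\qquad[F:K]<\infty.$$
Let $\varphi:G_F\twoheadrightarrow B$ be given by the Kummer characters of the $2d+5$ parameters of Proposition 3.1.

**2.** Given $f:S^{d-1}=\partial Q\to\Delta$, replace $\Delta$ by the barycentric subdivision of the simplicial mapping cylinder of $f$. Up to homotopy equivalence, $f$ is then the inclusion $\iota$ of Section 3. Let $\beta_f:A_f\twoheadrightarrow B$ be computed from $\mathcal S(\Delta)$ by Proposition 1.2.

**3.** Assertion (c) follows from Proposition 3.1(a),(b), since $K\subseteq F\subseteq\hat K$. Assertion (a) follows from Proposition 3.1(d), since non-trivial valuations on $F$ restrict to non-trivial valuations on $K$. Finally, if $K'/K$ has odd degree, then some residue field of the finite $F$-algebra $F\otimes_KK'$ has odd degree over $F$. So assertion (b) follows from Proposition 3.1(c). $\square$

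# 5 Undecidability

*Proof of Theorem 1:* By the Novikov–Boone theorem ([Ro], Chapter 12) there is a finitely presented group $\Pi$ with unsolvable word problem. Let $Y$ be a finite connected complex with fundamental group $\Pi$, and let $\sigma\in\pi_{d-1}(Y\vee S^{d-1})$ be the class of the sphere. For a word $u$ in the generators of $\Pi$, let
$$f_u:S^{d-1}\to Y\vee S^{d-1}$$
be the evident map representing $\sigma-u\cdot\sigma$; for $d=2$ this means the commutator of $\sigma$ and $u$. Attach a $d$-cell along the composite of $f_u$ with a self-map of degree $3$, and call the result $\Delta_u$. A triangulation of $\Delta_u$ and a simplicial representative of $f_u:S^{d-1}\to\Delta_u$ can be written down from $u$. By construction, this map has odd order.

If $u=1$ in $\Pi$, then $f_u$ is null-homotopic. Suppose that $u\neq1$. Collapsing the sphere defines an epimorphism $\pi_1(\Delta_u)\to\Pi$. The corresponding cover $\tilde\Delta_u$ consists of the universal cover $\tilde Y$, one $(d-1)$-sphere for each element of $\Pi$, and $d$-cells whose cellular boundaries are divisible by $3$. Hence
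$$H_{d-1}(\tilde\Delta_u,\mathbf F_3)=H_{d-1}(\tilde Y,\mathbf F_3)\oplus\mathbf F_3[\Pi].$$
A lift of $f_u$ has the component $1-u\neq0$ in the second summand, so $f_u$ is not null-homotopic in $\Delta_u$.

Now enumerate all words $u$ and apply Theorem 2 to the maps $f_u$. $\square$

*Proof of Theorem 1':* We use the standard passage from embedding problems to homogeneous spaces (cf. [PS]). Given $(\varphi,\beta)$, embed $A$ into some $SL_N(F)$. The group $B$ acts on $SL_N/\ker\beta$ from the right. Let $X$ be the twist of this variety by $\varphi$; it is a homogeneous space of $SL_N$.

A point of $X(E)$ is represented by some $g\in SL_N(E^{sep})$ with $g^{-1}\sigma(g)\in\beta^{-1}(\varphi(\sigma))$ for all $\sigma\in G_E$. Then $\sigma\mapsto g^{-1}\sigma(g)$ solves the embedding problem over $E$. Conversely, every solution has this form, because $H^1(E,SL_N)=1$.

Apply this to the problems of Theorem 1. Each space has a point over the fixed field of $\ker\varphi$, whose degree is a power of $2$, and a point over an extension of odd degree. So it has a zero-cycle of degree $1$. $\square$

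A solution of an embedding problem is **proper** if it is surjective, i.e. if it gives a field extension with Galois group $A$.

**Corollary 5.1** *Let $F$ be as in Theorem 1, or let $F$ be one of the fields $\mathbf Q_p(x,y)$ and $\mathrm{Frac}\,\mathbf F_p[[t,x,y]]$ with $p$ odd. There is a finite multiquadratic extension $L/F$ such that, for epimorphisms $A\twoheadrightarrow Gal(L/F)$ from finite $2$-groups of class $\leq 2$, neither solvability nor proper solvability is decidable.*

*Proof:* The proof of Theorem 2(c) uses only that $K\subseteq F\subseteq\hat K$. The two additional fields satisfy this with $d=2$ and suitable $k$ and $\mathfrak p$. So solvability is undecidable in all cases. A problem is solvable iff it is properly solvable for one of the finitely many subgroups of $A$ which map onto $Gal(L/F)$. Hence proper solvability is undecidable as well. $\square$
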